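\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\bs}{\boldsymbol}
\newcommand{\one}{\mathbf 1}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{The $*$-Markov theorem for projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
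We prove an analog of the Markov theorem for the $*$-Markov equations of a projective space of any dimension. A solution lies in the orbit of the initial solution if and only if it becomes the identity matrix when the variables are set equal to the $n$-th roots of unity. The main step is that the braid group acts freely and transitively on the exceptional bases of the $\GL_n$-equivariant $K$-theory of $\PP^{n-1}$, taken up to units. Transitivity is known to fail for the ordinary $K$-theory of $\PP^4$. The proof is a descent in a tree, which is a limit of complex hyperbolic spaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{$*$-Markov equations}

\subsubsection{}
By the Markov theorem, every nonzero integer solution of $a^2+b^2+c^2=abc$ can be reduced to $(3,3,3)$ by the braid group $\B_3$ and changes of sign. The solutions are the entries of the Gram matrices of full exceptional collections on $\PP^2$, see \cite{Ru}. G.\,Cotti and A.\,Varchenko \cite{CV1,CV2} found the following equivariant version of this equation for every projective space.

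Let $n\geq2$ and $\bs z=(z_1,\dots,z_n)$. Let $s_1,\dots,s_n$ be the elementary symmetric functions of $\bs z$. The ring
\[
R=\Z[s_1,\dots,s_{n-1},s_n^{\pm1}]
\]
of symmetric Laurent polynomials has the involution $f^*(\bs z)=f(z_1^{-1},\dots,z_n^{-1})$. For a matrix $G$ put $(G^\dag)_{ij}=G_{ji}^*$. The \emph{$*$-Markov equations} for $\PP^{n-1}$ are obtained by comparing the coefficients of the powers of $\lambda$ in
\begin{equation}\label{ME}
\det(\lambda G-G^\dag)=\prod_{i=1}^n(\lambda-\lambda_i),
\qquad
\lambda_i=(-1)^{n-1}\frac{z_i^n}{s_n}.
\end{equation}
The unknown $G$ is an upper triangular $n\times n$ matrix over $R$ with ones on the diagonal.

For $n=3$ and $(G_{12},G_{13},G_{23})=(a,b^*,c)$, system \eqref{ME} consists of the equation
\begin{equation}\label{ME3}
aa^*+bb^*+cc^*-abc=\frac{3s_1s_2-s_1^3}{s_3}
\end{equation}
and its conjugate. For $n=4$ it is the system of \cite[Appendix B]{CV2}.

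\subsubsection{}
The \emph{initial solution} is the Toeplitz matrix
\[
I=(s_{j-i})_{i,j=1}^n,\qquad s_0=1,\quad s_k=0\ \text{ for }k<0.
\]
Regard a solution $G$ as the Gram matrix of a sesquilinear form in a basis $e_1,\dots,e_n$. New solutions are produced by the \emph{mutations}
\begin{equation}\label{mut}
\tau_i\colon(\dots,e_i,e_{i+1},\dots)\mapsto(\dots,e_{i+1},\ e_i-G_{i,i+1}^*e_{i+1},\dots),
\end{equation}
which define an action of the braid group $\B_n$, and by the \emph{rescalings} of the basis vectors by units $\pm s_n^k$. Let $\Gamma$ be the group generated by mutations and rescalings. For $n=3$ these are the transformations $\tau_1,\tau_2,\lambda_{i,j},\mu_{i,j}$ of \cite{CV2}.

\subsection{$*$-Markov theorem}

It is asked in \cite[Section 1.3]{CV2} whether all solutions of \eqref{ME3} come from the initial one. We consider this question for all $n$.

Put $\eta=e^{2\pi\sqrt{-1}/n}$ and $\bs\eta=(1,\eta,\dots,\eta^{n-1})$. We call a solution $G$ \emph{normalized} if $G(\bs\eta)$ is the identity matrix $\one$. The initial solution is normalized, since $s_1,\dots,s_{n-1}$ vanish at $\bs\eta$.

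\begin{thm}\label{thmA}
Let $n\geq2$. For a solution $G$ of \eqref{ME} the following are equivalent:
\begin{enumerate}
\item[(i)] $G$ lies in the orbit $\Gamma I$;
\item[(ii)] $G$ is the Gram matrix of an exceptional basis of $K_0^{\GL_n}(\PP^{n-1})$;
\item[(iii)] $G$ is normalized.
\end{enumerate}
\end{thm}

See Section \ref{sec proofA}. Up to rescalings, the normalized solutions are parametrized by the cosets $\B_n/\langle\tau_{n-1}\cdots\tau_1\rangle$, see Corollary \ref{cor cosets}.

For $n=3$ every solution is normalized, so the question of \cite{CV2} has a positive answer, see Theorem \ref{thm three}. In general the normalization cannot be omitted. For every odd $n\geq7$ we construct a solution that is not normalized, see Theorem \ref{thm exotic}. We do not decide whether such solutions exist for $n=5$ or for even $n\geq 4$.

\subsection{Exceptional bases and exceptional collections}

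\subsubsection{}
A basis $e_1,\dots,e_n$ of the ordinary or equivariant $K$-theory of $\PP^{n-1}$ is \emph{exceptional} if the Euler form $\chi$ satisfies $\chi(e_i,e_i)=1$ and $\chi(e_j,e_i)=0$ for $j>i$. The constructibility problem asks if all exceptional bases are mutations of the Beilinson basis $[\OO],\dots,[\OO(n-1)]$, up to the obvious symmetries.

For the ordinary $K$-theory of $\PP^2$ the problem reduces to the Markov theorem. It was solved for $\PP^3$ by D.\,Nogin \cite{No}; see Y.-W.\,Fan and J.P.\,Whang \cite{FW} for a geometric descent for integer $4\times4$ matrices. R.\,Eliseev \cite{El} has recently shown that transitivity fails for $\PP^4$ and $\PP^6$. The equivariant problem was raised by A.\,Polishchuk \cite{Po2} for the action of a torus. We solve it for every block diagonal subgroup of $\GL_n$ larger than the diagonal torus.

\begin{thm}\label{thmB}
Let $L=\GL_{n_1}\times\dots\times\GL_{n_m}\subset\GL_n$, where $n_1+\dots+n_m=n$ and $n_1\geq2$. Then $\B_n$ acts freely and transitively on the exceptional bases of $K_0^L(\PP^{n-1})$, where each basis vector is taken up to sign and up to a one-dimensional character of $L$.
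\end{thm}

See Theorems \ref{thm trans} and \ref{thm free}. Thus it is enough that the Laurent polynomials be symmetric in two of the $n$ variables. Our proof does not apply to the torus itself.

\subsubsection{}
A.\,Bondal and A.\,Polishchuk \cite{BP} conjectured that mutations and shifts act transitively on the full exceptional collections of a triangulated category. This is false in general \cite{CHS}, even for smooth projective varieties \cite{Nor}. It holds for $\PP^2$, see \cite{Ru}. For $\PP^3$ it was proved by Polishchuk \cite{Po1} for collections of vector bundles, and by A.\,Nordskova and M.\,Van den Bergh \cite{NV} for all collections. Theorem \ref{thmB} has the following consequence in all dimensions.

\begin{cor}\label{corC}
Let $\mathfrak E$ be a full exceptional collection in $\D^b(\PP^{n-1})$. There is a unique braid $\beta$ such that $\beta\mathfrak E$ has the same $\GL_n$-equivariant classes as $(\OO,\dots,\OO(n-1))$, up to units. If $\mathfrak E$ consists of sheaves, then $\beta\mathfrak E\cong(\OO,\dots,\OO(n-1))$ up to shifts.
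\end{cor}

See Section \ref{sec coll}. For collections of complexes we make no claim beyond the equality of classes.

\subsection{Relation to hyperbolic geometry}

\subsubsection{}
Another problem posed in \cite{CV2} is to relate the $*$-Markov equation to hyperbolic geometry. Our proof rests on such a relation.

Consider the values of $\bs z$ at which $*$ acts on symmetric functions as complex conjugation. Because of the symmetry, this set is not compact: it contains points with $z_2=1/\bar z_1$ and $|z_1|$ arbitrarily large. On an unbounded open part of it the Hermitian form $I+I^\dag$ has signature $(1,n-1)$. There every exceptional class defines a point of the complex hyperbolic space, and a mutation is the central symmetry of one point about another. As $|z_1|\to\infty$ the hyperbolic space degenerates to a tree, and the distances become degrees of polynomials. The descent is carried out in that tree.

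The tree does not identify different exceptional classes. The reason is that the same Hermitian form is positive definite near the roots of unity.

\subsubsection{}
The positivity of the Euler form at roots of unity was discovered by Polishchuk \cite{Po2}. Our computation of the signature is an instance of the one made by F.\,Beukers and G.\,Heckman \cite{BeH} for hypergeometric groups. Central symmetries of hyperbolic space were applied to those groups by E.\,Fuchs, C.\,Meiri and P.\,Sarnak \cite{FMS}. The degeneration of hyperbolic spaces to trees is due to J.\,Morgan and P.\,Shalen \cite{MS}. The descent is modeled on Nielsen's cancellation method, as used by E.\,Artin \cite{Ar} to characterize braids among the automorphisms of a free group.

\subsection{Plan of exposition}
Section \ref{sec bases} fixes the notation for the equivariant $K$-theory and describes mutations by reflections. In Section \ref{sec tree} we construct the tree metric. Theorem \ref{thmB} is proved in Section \ref{sec descent}, Theorem \ref{thmA} in Section \ref{sec norm}, and Corollary \ref{corC} in Section \ref{sec coll}. Appendix \ref{app} contains the solutions that are not normalized.

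\section{Exceptional bases}\label{sec bases}

\subsection{Equivariant $K$-theory}

In Sections \ref{sec bases}--\ref{sec descent} we fix a group $L$ as in Theorem \ref{thmB}. Its representation ring $R_L$ consists of the Laurent polynomials in $\bs z$ with integer coefficients that are symmetric in each block of variables. The units of $R_L$ are the monomials lying in $R_L$, taken with sign $\pm$. They satisfy $\nu\nu^*=1$.

We use the standard presentation
\[
K_L:=K_0^L(\PP^{n-1})=R_L[X^{\pm1}]\Big/\prod_{i=1}^n(1-z_iX),\qquad X=[\OO(1)],\quad X^*=X^{-1}.
\]
The Euler form is given by the localization formula
\[
\chi(f,g)=\ell(f^*g),\qquad
\ell(f)=\sum_{i=1}^n\frac{f|_{X=1/z_i}}{\prod_{j\ne i}(1-z_i/z_j)}.
\]
It is $R_L$-linear in the second argument. Let $h_k$ be the complete symmetric functions of $\bs z$, with $h_k=0$ for $k<0$. Then
\begin{equation}\label{ell}
\ell(X^k)=h_k^*\quad\text{for }k>-n,\qquad \ell(X^{-n})=(-1)^{n-1}s_n.
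\end{equation}
The localization formula also gives Serre duality,
\begin{equation}\label{serre}
\ell(f)^*=\ell(\kappa f^*),\qquad \chi(f,g)^*=\chi(g,\kappa f),\qquad
\kappa=(-1)^{n-1}s_n^{-1}X^{-n}.
\end{equation}

By \eqref{ell}, the Beilinson basis $\bs b=(1,X,\dots,X^{n-1})$ is exceptional, with Gram matrix $B=(h^*_{j-i})$. Formula \eqref{mut} defines an action of $\B_n$ on exceptional bases, see \cite[Section 2]{CV1}. This action descends to bases taken up to rescalings by units.

\begin{lem}\label{lem gram}
\begin{enumerate}
\item[(i)] If $G$ is the Gram matrix of an exceptional basis, then $G^{-1}G^\dag$ is the matrix of multiplication by $\kappa$ in that basis. In particular, $G$ satisfies \eqref{ME}.
\item[(ii)] There is an exceptional basis $\bs\epsilon=(\epsilon_1,\dots,\epsilon_n)$ with Gram matrix $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{serre}, since the eigenvalues of $X$ are $1/z_1,\dots,1/z_n$. For part (ii), let $J$ be the permutation matrix reversing the order, let $E=\operatorname{diag}((-1)^i)$, and put $P=B^{-1}JE$. We have $(B^\dag)^{-1}=((-1)^{i-j}s_{i-j})$. Hence $P^\dag BP=EJ(B^\dag)^{-1}JE=I$.
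\end{proof}

\subsection{Roots and reflections}

Define a Hermitian form on $K_L$ by
\[
H(v,w)=\chi(v,w)+\chi(w,v)^*.
\]
An element $v$ is a \emph{root} if $H(v,v)=2$. A root defines the \emph{reflection}
\[
r_v(w)=w-H(v,w)\,v.
\]
This is an involution preserving $H$. It does not change if $v$ is multiplied by a unit.

The vectors of an exceptional basis are roots. In terms of reflections, the mutations are
\begin{equation}\label{mutr}
\tau_i\colon(e_i,e_{i+1})\mapsto(e_{i+1},\,r_{e_{i+1}}e_i),\qquad
\tau_i^{-1}\colon(e_i,e_{i+1})\mapsto(r_{e_i}e_{i+1},\,e_i).
\end{equation}
The next lemma is the classical identity of Coxeter.

\begin{lem}\label{lem cox}
For any exceptional basis, the product $r_{e_1}\cdots r_{e_n}$ is the multiplication by $-\kappa$.
\end{lem}

\begin{proof}
Let $v'=r_{e_1}\cdots r_{e_n}v$. The reflection $r_{e_i}$ changes only the $i$-th coordinate, and $H$ has the matrix $G+G^\dag$. Therefore
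\[
v_i'=v_i-\Big(\sum_{j<i}G^\dag_{ij}v_j+2v_i+\sum_{j>i}G_{ij}v_j'\Big).
\]
This says that $Gv'=-G^\dag v$. Now apply Lemma \ref{lem gram}.
\end{proof}

\section{Tree of roots}\label{sec tree}

\subsection{Degree and real specializations}

Put $x=z_1+z_2$ and
\[
\Lambda=\Z[(z_1z_2)^{\pm1},z_3^{\pm1},\dots,z_n^{\pm1}].
\]
Since $n_1\geq2$, we have $R_L\subset\Lambda[x]$. For a nonzero $f\in R_L$ let $\deg f$ be its degree in $x$. We have $\deg f^*=\deg f$, because $x^*=x/(z_1z_2)$. We also have
\begin{equation}\label{degs}
\deg s_k=1\quad\text{for }0<k<n,\qquad \deg h_k=k\quad\text{for }k\geq0.
\end{equation}

Let $p=(u,z_3,\dots,z_n)$ be a point of the compact torus $(S^1)^{n-1}$, and let $t\in\R$. Denote by $f(p,t)$ the value of $f\in\Lambda[x]$ at
\[
z_1z_2=u^2,\qquad x=tu.
\]
Then $f^*(p,t)=\overline{f(p,t)}$. A nonzero $f$ cannot vanish on a nonempty open subset of $(S^1)^{n-1}\times\R$.

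Use the basis $\bs\epsilon$ to identify $K_L$ with $R_L^n$. Then $v\in K_L$ specializes to a vector $v(p,t)\in\C^n$. By \eqref{degs}, the matrix $I+I^\dag$ of $H$ specializes to a Hermitian matrix of the form
\[
H_{p,t}=H'_p+tH''_p.
\]
Signature $(1,n-1)$ will mean one positive and $n-1$ negative eigenvalues.

\begin{lem}\label{lem sign}
There exist a nonempty open set $U\subset(S^1)^{n-1}$ and $t_0\in\R$ such that for every $p\in U$,
\begin{enumerate}
\item[(i)] the form $H_{p,t_0}$ is positive definite;
\item[(ii)] the form $H_{p,t}$ has signature $(1,n-1)$ for all sufficiently large $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $t_0=-2\cos(\pi/n)$. The polynomial $1+t_0y+y^2$ divides $1+y^n$. Hence there is a point $p_0$ of the torus with $u=1$ and
\[
\prod_{i=3}^n(1+z_iy)=\frac{1+y^n}{1+t_0y+y^2}.
\]
At this point
\begin{equation}\label{gen}
\sum_{k=0}^ns_k(p_0,t)\,y^k=(1+y^n)\,\frac{1+ty+y^2}{1+t_0y+y^2}.
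\end{equation}
In particular $s_n(p_0,t)=1$. Since $s_k^*=s_{n-k}/s_n$, the matrix $H_{p_0,t}$ is circulant, with first row $(2,s_1,\dots,s_{n-1})$. Its eigenvalues are the values of \eqref{gen} at the $n$-th roots of unity,
\[
2\,\frac{2\cos(2\pi j/n)+t}{2\cos(2\pi j/n)+t_0},\qquad j=0,\dots,n-1.
\]
The denominator is positive for $j=0$ and negative for all other $j$. So $H_{p_0,t_0}=2\cdot\one$, and $H''_{p_0}$ has signature $(1,n-1)$. Let $U$ be a neighborhood of $p_0$ on which $H_{p,t_0}$ is positive definite and $H''_p$ has signature $(1,n-1)$.
\end{proof}

\subsection{Two inequalities}

The next lemma expresses the hyperbolicity of the complex hyperbolic space.

\begin{lem}\label{lem ineq}
Let $\langle\,,\rangle$ be a Hermitian form of signature $(1,n-1)$ on $\C^n$. Let $v_1,\dots,v_4$ be vectors with $\langle v_i,v_i\rangle=1$, and put $c_{ij}=|\langle v_i,v_j\rangle|$. Then
\[
c_{ij}\geq1,\qquad c_{12}c_{34}\leq6\max(c_{13}c_{24},\,c_{14}c_{23}).
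\]
\end{lem}

\begin{proof}
Choose coordinates in which $\langle(a,\xi),(a',\xi')\rangle=\bar aa'-(\xi,\xi')$ and $v_4=(1,0)$. Here $(\,,)$ is the standard Hermitian product on $\C^{n-1}$. For $i\leq3$ write $v_i=a_i(1,\xi_i)$, and put $\gamma_{ij}=1-(\xi_i,\xi_j)$. Then
\[
|a_i|^2\gamma_{ii}=1,\qquad c_{i4}=|a_i|,\qquad c_{ij}=|a_ia_j\gamma_{ij}|\qquad(i,j\leq3).
\]
Hence $0<\gamma_{ii}\leq1$ and $c_{i4}\geq1$. The first inequality follows by symmetry.

We have the identities
\begin{align*}
\gamma_{12}&=\gamma_{13}+\gamma_{32}-\gamma_{33}-(\xi_1-\xi_3,\xi_2-\xi_3),\\
2\operatorname{Re}\gamma_{i3}&=|\xi_i-\xi_3|^2+\gamma_{ii}+\gamma_{33}.
\end{align*}
Let $\mu=\max(|\gamma_{13}|,|\gamma_{23}|)$. By the second identity, each of $\gamma_{33}$, $|\xi_1-\xi_3|^2$, $|\xi_2-\xi_3|^2$ is at most $2\mu$. By the first identity, $|\gamma_{12}|\leq6\mu$. It remains to multiply by $|a_1a_2a_3|$.
\end{proof}

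\subsection{Metric on roots}

Let $\T$ be the set of all roots of $K_L$ modulo units. We denote a root and the corresponding point of $\T$ by the same letter. For roots $v,w$ we have $H(v,w)\ne0$ by Lemmas \ref{lem sign} and \ref{lem ineq}. Define
\[
\rho(v,w)=\deg H(v,w)\in\Z_{\geq0}.
\]

\begin{thm}\label{thm metric}
The function $\rho$ is a metric on $\T$ with the following properties.
\begin{enumerate}
\item[(i)] Any four points satisfy
\begin{equation}\label{four}
\rho(v_1,v_2)+\rho(v_3,v_4)\leq\max\big(\rho(v_1,v_3)+\rho(v_2,v_4),\ \rho(v_1,v_4)+\rho(v_2,v_3)\big).
\end{equation}
\item[(ii)] The reflection $r_v$ is an isometry of $\T$ fixing $v$, and $\rho(w,r_vw)=2\rho(v,w)$.
\item[(iii)] We have $\rho(X^i,X^j)=|i-j|$ for $|i-j|\leq n$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $p\in U$ at which the leading coefficients of the six polynomials $H(v_i,v_j)\in\Lambda[x]$ do not vanish. Then $|H(v_i,v_j)(p,t)|$ is asymptotic to a positive multiple of $t^{\rho(v_i,v_j)}$ as $t\to+\infty$. Apply Lemma \ref{lem ineq} to the form $\frac12H_{p,t}$ and the vectors $v_i(p,t)$. This gives \eqref{four}.

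The function $\rho$ is symmetric and $\rho(v,v)=0$. The triangle inequality is the case $v_3=v_4$ of \eqref{four}.

Assume that $\rho(v,w)=0$. Then $\varphi=H(v,w)$ lies in $\Lambda$, so its value at $(p,t)$ does not depend on $t$. Let $p\in U$. The Cauchy--Schwarz inequality at $t=t_0$ gives $|\varphi(p)|\leq2$. Lemma \ref{lem ineq} for large $t$ gives $|\varphi(p)|\geq2$. Therefore $\varphi\varphi^*=4$ in $\Lambda$. A divisor of $4$ in $\Lambda$ is an integer multiple of a monomial. Hence $\varphi=2\nu$, where $\nu$ is a unit of $R_L$. Then
\[
H(w-\nu v,\,w-\nu v)=2-\nu\varphi^*-\nu^*\varphi+2=0.
\]
The form $H_{p,t}$ is positive definite on a nonempty open set of pairs $(p,t)$. The vector $w-\nu v$ vanishes on that set, so $w=\nu v$. Thus $\rho$ is a metric.

Part (ii) follows from the formula $H(w,r_vw)=2-H(v,w)H(v,w)^*$. For $0<j-i\leq n$, formula \eqref{ell} shows that $H(X^i,X^j)-h^*_{j-i}$ is zero or a unit. So part (iii) follows from \eqref{degs}.
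\end{proof}

\subsection{Directions}

Inequality \eqref{four} characterizes the subsets of metric trees. We derive from it the facts about trees that we need.

We say that $y\in\T$ lies \emph{between} $v$ and $w$ if the nonnegative number
\[
(v|w)_y=\rho(v,y)+\rho(y,w)-\rho(v,w)
\]
is zero. Otherwise we write $v\sim_yw$. Inequality \eqref{four} can be rewritten as
\[
(v|w)_y\geq\min\big((v|v')_y,\ (v'|w)_y\big).
\]
Hence $\sim_y$ is an equivalence relation on $\T\setminus\{y\}$. Its classes are the directions at $y$. By Theorem \ref{thm metric}(ii), the reflection $r_y$ moves every direction at $y$:
\begin{equation}\label{flip}
v\not\sim_yr_yv\qquad\text{for all }v.
\end{equation}

A sequence $y_0,\dots,y_m$ in $\T$ is called \emph{straight} if consecutive points are distinct and $y_i$ lies between $y_{i-1}$ and $y_{i+1}$ for $0<i<m$.

\begin{lem}\label{lem straight}
\begin{enumerate}
\item[(i)] For a straight sequence we have $\rho(y_0,y_m)=\sum_{i=1}^m\rho(y_{i-1},y_i)$.
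\item[(ii)] If $y$ and $y'$ lie between $v$ and $w$, and $\rho(v,y)=\rho(v,y')$, then $y=y'$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (i) by induction. Let $m\geq2$ and $y=y_{m-1}$. By the induction hypothesis, $(y_0|y_{m-2})_y=2\rho(y_{m-2},y)>0$. So $y_0\sim_yy_{m-2}$, while $y_{m-2}\not\sim_yy_m$. Hence $y$ lies between $y_0$ and $y_m$, as required.

In (ii), inequality \eqref{four} gives $\rho(y,y')+\rho(v,w)\leq\rho(v,w)$.
\end{proof}

\section{Descent}\label{sec descent}

\subsection{Minimal bases}

Let $o\in\T$ be the point given by the root $1=X^0$. For an exceptional basis $\bs e=(e_1,\dots,e_n)$ put $d_i=\rho(o,e_i)$ and $r_i=r_{e_i}$. The points $e_1,\dots,e_n$ of $\T$ are distinct.

The \emph{height} of $\bs e$ is the pair of nonnegative integers
\[
\Big(\sum_{i=1}^nd_i,\ \ \sum_{i=1}^ni\,d_i\Big).
\]
We order heights lexicographically. A basis is \emph{minimal} if it has the least height in its $\B_n$-orbit. Every orbit contains a minimal basis.

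\begin{lem}\label{lem min}
Let $\bs e$ be a minimal basis.
\begin{enumerate}
\item[(i)] For $i<n$ we have $e_{i+1}\sim_{e_i}o$. In particular, $e_i\ne o$.
\item[(ii)] For $i>1$ we have $r_ie_{i-1}\not\sim_{e_i}o$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that (i) fails. Then $d_{i+1}=d_i+\rho(e_i,e_{i+1})>d_i$. By \eqref{mutr}, the braid $\tau_i^{-1}$ replaces $(e_i,e_{i+1})$ with $(r_ie_{i+1},e_i)$. We have
\[
\rho(o,r_ie_{i+1})\leq d_i+\rho(e_i,r_ie_{i+1})=d_{i+1}.
\]
If the inequality is strict, the first component of the height decreases. If it is an equality, the numbers $d_i$ and $d_{i+1}$ are interchanged. Then the first component is unchanged and the second decreases by $d_{i+1}-d_i$. Both cases contradict minimality.

Assume that (ii) fails. Then $e_{i-1}\not\sim_{e_i}o$ by \eqref{flip}. Hence
\[
\rho(o,r_ie_{i-1})<d_i+\rho(e_i,r_ie_{i-1})=d_i+\rho(e_i,e_{i-1})=d_{i-1}.
\]
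The braid $\tau_{i-1}$ replaces $(e_{i-1},e_i)$ with $(e_i,r_ie_{i-1})$ and decreases the height. This is again a contradiction.
\end{proof}

\subsection{Transitivity}

\begin{thm}\label{thm trans}
Any two minimal bases of $K_L$ coincide up to rescalings. Consequently, $\B_n$ acts transitively on the exceptional bases taken up to rescalings.
\end{thm}

\begin{proof}
Let $\bs e$ be a minimal basis. Put $g_0=\operatorname{id}$, $g_i=r_1\cdots r_i$, and $e_0=e_{n+1}=o$. Define points of $\T$ by
\[
q_0=o,\qquad q_i=g_{i-1}e_i=g_ie_i\quad(1\leq i\leq n),\qquad q_{n+1}=g_no.
\]
For $1\leq i\leq n$ the isometry $g_i^{-1}$ acts by
\begin{equation}\label{triple}
(q_{i-1},\,q_i,\,q_{i+1})\mapsto(r_ie_{i-1},\,e_i,\,e_{i+1}).
\end{equation}

Suppose that $e_i\ne o$. Then $e_{i+1}\sim_{e_i}o$; this is Lemma \ref{lem min}(i) for $i<n$ and is clear for $i=n$. Also $r_ie_{i-1}\not\sim_{e_i}o$; this is Lemma \ref{lem min}(ii) for $i>1$ and is \eqref{flip} for $i=1$. Therefore $r_ie_{i-1}\not\sim_{e_i}e_{i+1}$. By \eqref{triple}, the point $q_i$ lies between $q_{i-1}$ and $q_{i+1}$.

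By Lemma \ref{lem min}(i), among $e_1,\dots,e_n$ only the last point can equal $o$. If $e_n\ne o$, then the sequence $q_0,\dots,q_{n+1}$ is straight. If $e_n=o$, then $q_0,\dots,q_n$ is straight and $q_n=q_{n+1}$. In both cases Lemma \ref{lem straight}(i) shows that all $q_i$ lie between $o$ and $q_{n+1}$, and
\[
0<\rho(o,q_1)<\dots<\rho(o,q_n)\leq\rho(o,q_{n+1}).
\]

By Lemma \ref{lem cox} we have $q_{n+1}=X^{-n}$ in $\T$. So $\rho(o,q_{n+1})=n$ by Theorem \ref{thm metric}(iii). The distances are integers, hence $\rho(o,q_i)=i$ for $1\leq i\leq n$. The point $X^{-i}$ also lies between $o$ and $X^{-n}$, at distance $i$ from $o$. Lemma \ref{lem straight}(ii) gives
\[
q_i=X^{-i},\qquad i=1,\dots,n.
\]

Finally, $r_{q_i}=g_{i-1}r_ig_{i-1}^{-1}$, so $g_i=r_{q_i}\cdots r_{q_1}$. Thus the points $e_i=g_i^{-1}q_i$ do not depend on the minimal basis.
\end{proof}

\subsection{Freeness}

Put $\sigma_i=r_{\epsilon_i}$, where $\bs\epsilon$ is the basis with Gram matrix $I$.

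\begin{lem}\label{lem words}
Let $i_0,\dots,i_m$ be indices with $m\geq1$ and $i_{k-1}\ne i_k$ for all $k$. Then
\[
\rho(\epsilon_{i_0},\ \sigma_{i_1}\cdots\sigma_{i_{m-1}}\epsilon_{i_m})=m.
\]
The group generated by $\sigma_1,\dots,\sigma_n$ is the free product of the groups $\langle\sigma_i\rangle\cong\Z_2$.
\end{lem}

\begin{proof}
By \eqref{degs} we have $\rho(\epsilon_i,\epsilon_j)=1$ for $i\ne j$. For $i\ne j$ and $j\ne k$ the polynomial
\[
H(\epsilon_i,\sigma_j\epsilon_k)=H(\epsilon_i,\epsilon_k)-H(\epsilon_i,\epsilon_j)H(\epsilon_j,\epsilon_k)
\]
has degree $2$. So the triple $(\epsilon_i,\epsilon_j,\sigma_j\epsilon_k)$ is straight. Any three consecutive points of the sequence
\[
\epsilon_{i_0},\quad\epsilon_{i_1},\quad\sigma_{i_1}\epsilon_{i_2},\quad\dots,\quad\sigma_{i_1}\cdots\sigma_{i_{m-1}}\epsilon_{i_m}
\]
form an isometric image of such a triple. The formula now follows from Lemma \ref{lem straight}(i). Since $\rho(\epsilon_{i_0},\epsilon_{i_m})\leq1$, it shows that a nonempty reduced word in the $\sigma_i$ is not the identity.
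\end{proof}

\begin{thm}\label{thm free}
The group $\B_n$ acts freely on the exceptional bases of $K_L$ taken up to rescalings.
\end{thm}

\begin{proof}
By Theorem \ref{thm trans} it is enough to consider the stabilizer of $\bs\epsilon$. By \eqref{mutr}, mutations act on the reflections of a basis by the Hurwitz moves
\[
(r_i,r_{i+1})\mapsto(r_{i+1},\,r_{i+1}r_ir_{i+1}).
\]
A braid fixing $\bs\epsilon$ up to rescalings therefore fixes the tuple $(\sigma_1,\dots,\sigma_n)$. By Lemma \ref{lem words}, it lies in the kernel of the Artin representation $\B_n\to\operatorname{Aut}(\Z_2*\dots*\Z_2)$. This representation is faithful by a theorem of J.\,Birman and H.\,Hilden \cite{BiH}.
\end{proof}

Theorem \ref{thmB} is proved.

\section{Normalized solutions}\label{sec norm}

\subsection{From solutions to bases}

In this section $L=\GL_n$ and $K=K_L$. The substitution $X\mapsto1/z_1$ identifies $K$ with the ring of Laurent polynomials symmetric in $z_2,\dots,z_n$. If $s_k'$ are the elementary symmetric functions of those variables, then
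\begin{equation}\label{Kring}
K=\Z[z_1^{\pm1},s_1',\dots,s_{n-2}',(s'_{n-1})^{\pm1}].
\end{equation}
So $K$ is a regular factorial domain. Its units are $\pm X^as_n^b$ with $a,b\in\Z$.

Let $G$ be a normalized solution of \eqref{ME}. Put $C=G^{-1}G^\dag$. Then $C^\dag GC=G$, and the eigenvalues of $C$ are the distinct elements $\lambda_1,\dots,\lambda_n$ of $\Q(\bs z)$. Define
\[
\Pi_m=\prod_{j\ne m}\frac{C-\lambda_j}{\lambda_m-\lambda_j},\qquad
A=\sum_{m=1}^nz_m^{-1}\,\Pi_m.
\]
The matrix $A$ will play the role of the multiplication by $X$.

\begin{lem}\label{lem A}
The entries of $A$ lie in $R$, and $A^\dag GA=G$.
\end{lem}

\begin{proof}
Write
\[
D=\prod_{i<j}(z_i^n-z_j^n)=\Delta D',\qquad
\Delta=\prod_{i<j}(z_i-z_j),\qquad
D'=\prod_{i<j}\ \prod_{k=1}^{n-1}(z_i-\eta^kz_j).
\]
The entries of $D\,\Pi_m$ lie in $\Z[\bs z^{\pm1}]$. We claim that they are divisible by $D'$.

Consider a component $Y=\{z_i=\eta^kz_j\}\subset(\C^\times)^n$ of the zero set of $D'$. It contains a point $\bs\eta'$ obtained from $\bs\eta$ by a permutation of coordinates. Since $G$ is symmetric in $\bs z$, we have $G(\bs\eta')=\one$. On the compact torus $(S^1)^n$ the operation $\dag$ is the Hermitian conjugation. Choose a neighborhood $V$ of $\bs\eta'$ in this torus on which the eigenvalues of $G+G^\dag$ lie in the interval $[1,3]$.

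At the points of $V$ where $D\ne0$, the operator $C$ is unitary for $G+G^\dag$. Hence $\Pi_m$ is an orthogonal projector for this form, and its entries are bounded on that set. So $D\,\Pi_m$ vanishes on $V\cap Y$ by continuity. The set $V\cap Y$ is Zariski dense in $Y$. Therefore the entries of $D\,\Pi_m$ are divisible by $z_i-\eta^kz_j$.

The linear factors of $D'$ are pairwise coprime, and $D'$ is a primitive polynomial with integer coefficients. This proves the claim. Thus $\Delta A$ has entries in $\Z[\bs z^{\pm1}]$.

A permutation of the variables fixes $C$ and permutes the summands of $A$. So the entries of $\Delta A$ are antisymmetric Laurent polynomials. They are divisible by $\Delta$, and the entries of $A$ lie in $R$.

At a point of $(S^1)^n$ where $D\ne0$, the numbers $\lambda_m$ are distinct and have modulus one. Since $C^\dag GC=G$, the eigenlines of $C$ are pairwise orthogonal for $G$. The operator $A$ acts on these lines by numbers of modulus one. So $A^\dag GA=G$ at all such points, and hence identically.
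\end{proof}

\begin{prop}\label{prop iso}
Every normalized solution is the Gram matrix of an exceptional basis of $K$.
\end{prop}

\begin{proof}
Consider $M=R^n$ with the form $\chi_G(v,w)=v^\dag Gw$. We have $\prod_i(1-z_iA)=0$. By Lemma \ref{lem A}, the matrix $A$ makes $M$ a $K$-module on which $X$ acts by an isometry of $\chi_G$. By the definition of $A$, the element $\kappa$ acts as $C$.

The ring $K$ is finite and free over the regular ring $R$, and $M$ is free over $R$. Hence $M$ is a maximal Cohen--Macaulay $K$-module. Since $K$ is regular, $M$ is projective by the Auslander--Buchsbaum formula. It has rank one, because $M$ and $K$ have the same rank over $R$. Since $K$ is factorial, $M$ is free. Identify $M$ with $K$.

As $X$ is an isometry, we have $\chi_G(f,g)=\chi_G(1,f^*g)$. The Gram matrix of $\chi$ is invertible over $R$. So there is a unique $\nu\in K$ with $\chi_G(1,g)=\ell(\nu g)$ for all $g$, and
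\[
\chi_G(f,g)=\ell(\nu f^*g).
\]
The Gram matrix of $\chi_G$ is invertible too, hence $\nu$ is a unit. In particular, $\nu\nu^*=1$.

Since $\kappa$ acts as $G^{-1}G^\dag$, we have
\[
\chi_G(f,g)^*=\chi_G(g,\kappa f)=\ell(\nu\kappa fg^*).
\]
By \eqref{serre} the left-hand side equals $\ell(\nu^*\kappa fg^*)$. Therefore $\nu=\nu^*$, and $\nu=\pm1$.

We conclude that $G=\pm P^\dag BP$ for some $P\in\GL_n(R)$. Both $G$ and $B$ equal $\one$ at $\bs\eta$, so the sign is plus.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{sec proofA}

The initial solution is normalized, and this property is preserved by mutations, their inverses, and rescalings. So (i) implies (iii). By Proposition \ref{prop iso}, (iii) implies (ii). By Theorem \ref{thm trans} and Lemma \ref{lem gram}(ii), (ii) implies (i).\qed

\begin{cor}\label{cor cosets}
Let $\delta=\tau_{n-1}\cdots\tau_1$. The map $\beta\mapsto\beta B$ induces a bijection from $\B_n/\langle\delta\rangle$ onto the set of normalized solutions taken up to rescalings.
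\end{cor}

\begin{proof}
Two bases have the same Gram matrix if and only if they differ by an isometry of $\chi$. An isometry commutes with $\kappa$ by \eqref{serre}. The eigenvalues of $\kappa$ are distinct, so $X$ is a polynomial in $\kappa$ over the fraction field of $R$. Hence an isometry is $K$-linear. Thus the isometries are the multiplications by the units $\pm X^as_n^b$.

The braid $\delta$ sends a basis $\bs e$ to $(e_2,\dots,e_n,\,r_{e_n}\cdots r_{e_2}e_1)$. The last vector is $\kappa^{-1}e_1$ by Lemma \ref{lem cox}. So $\delta\bs b=X\bs b$ up to rescalings. Braids commute with isometries, hence $X^a\beta\bs b=\beta\delta^a\bs b$ up to rescalings. The corollary now follows from Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

\subsection{Projective plane}

For $n=3$ the normalization follows from the usual descent on degrees, cf.\ \cite{CKV}.

\begin{thm}\label{thm three}
Every solution of \eqref{ME3} is normalized, and hence lies in the orbit of the initial solution.
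\end{thm}

\begin{proof}
Substitute $s_1=s_2=y$ and $s_3=1$. The involution becomes trivial, and we obtain $a,b,c\in\Z[y]$ with
\begin{equation}\label{line}
a^2+b^2+c^2-abc=3y^2-y^3.
\end{equation}
The point $\bs\eta$ corresponds to $y=0$. We must show that $a,b,c$ vanish there. This property and equation \eqref{line} are preserved by permutations, by changes of two signs, and by the involution $c\mapsto ab-c$.

No coordinate of a solution of \eqref{line} is constant. Indeed, if $a\in\Z$, then $b^2-abc+c^2$ has degree $3$. For $a=\pm2$ this expression is a square. For all other $a$ it is a quadratic form in $b,c$ without nontrivial rational zeros. In both cases its degree cannot be odd.

Choose a triple with the least sum of degrees in its orbit, and assume that $\deg a\leq\deg b\leq\deg c$. Let $c'=ab-c$. Then $\deg c'\geq\deg c$, and so $\deg c'\geq\deg(ab)$. We have
\[
cc'=a^2+b^2-3y^2+y^3.
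\]
The degree of the left-hand side is at least $\deg a+\deg b+\deg c>2\deg b$. This forces $\deg a=\deg b=\deg c=1$.

By \eqref{line} the product of the leading coefficients is $1$. After changing signs, $(a,b,c)=(y+\alpha_1,y+\alpha_2,y+\alpha_3)$ with integer $\alpha_i$. The coefficients of $y^2$ and $y$ in \eqref{line} give $\sum\alpha_i=0$ and $\sum_{i<j}\alpha_i\alpha_j=0$. Hence $\sum\alpha_i^2=0$, and $a=b=c=y$.
\end{proof}

\section{Exceptional collections}\label{sec coll}

\subsection{Mutations of sheaves}

The mutations of objects are
\begin{align*}
\mathbb L_EF&=\Cone\big(\RHom(E,F)\otimes E\to F\big),\\
\mathbb R_EF&=\Cone\big(F\to\RHom(F,E)^*\otimes E\big)[-1].
\end{align*}
If $(E,F)$ is an exceptional pair, then $\mathbb R_E\mathbb L_EF\cong F$. For a full exceptional collection on $\PP^{n-1}$ we have
\begin{equation}\label{helix}
\mathbb L_{E_1}\cdots\mathbb L_{E_{n-1}}E_n\cong E_n(-n)[n-1].
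\end{equation}
These facts and the next lemma are due to Bondal \cite{Bo}. We recall the proof of the lemma.

\begin{lem}\label{lem sheaves}
If a full exceptional collection on $\PP^{n-1}$ consists of shifts of sheaves, then so do all of its mutations.
\end{lem}

\begin{proof}
We may assume that the $E_i$ are sheaves. If $E$ is a sheaf, then $\mathbb L_E$ sends $\D^{\geq a}$ to $\D^{\geq a-1}$, and $\mathbb R_E$ sends $\D^{\leq a}$ to $\D^{\leq a+1}$. Let $F_k=\mathbb L_{E_{n-k}}\cdots\mathbb L_{E_{n-1}}E_n$. Then $F_k\in\D^{\geq-k}$. The same object is obtained from \eqref{helix} by $n-1-k$ right mutations, so $F_k\in\D^{\leq-k}$. Thus every $F_k$ is a shift of a sheaf.

In particular, this holds for $\mathbb L_{E_{n-1}}E_n$ and $\mathbb R_{E_1}(E_n(-n))$. By \eqref{helix}, the rotated collection $(E_n(-n),E_1,\dots,E_{n-1})$ is again a full exceptional collection of sheaves. Applying the argument to all rotations covers both mutations of every adjacent pair.
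\end{proof}

\subsection{Proof of Corollary \ref{corC}}

By \cite[Lemma 2.2]{Po2}, every exceptional object of $\D^b(\PP^{n-1})$ has a $\GL_n$-equivariant structure, unique up to a character. By \cite[Lemma 2.1]{Po2}, the equivariant classes of a full exceptional collection form an exceptional basis of $K$. Mutations of collections induce the mutations \eqref{mutr} of their classes, see \cite[Section 2]{CV1}. So the first statement follows from Theorem \ref{thmB}.

Let $\mathfrak E$ consist of sheaves. By Lemma \ref{lem sheaves}, the $i$-th object of $\beta\mathfrak E$ is a shift of a sheaf $F$. This sheaf is $\GL_n$-equivariant, hence locally free. Its class in $K_0(\PP^{n-1})$ is $\pm[\OO(i-1)]$. So $F$ has rank one and degree $i-1$, that is, $F\cong\OO(i-1)$.\qed

\appendix

\section{Solutions that are not normalized}\label{app}

\begin{thm}\label{thm exotic}
Let $n=2k+1\geq7$. Then \eqref{ME} has a solution with $G_{12}=2$. This solution is not normalized and does not lie in $\Gamma I$.
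\end{thm}

We construct a family of matrices for which \eqref{ME} becomes a system of linear equations.

\subsection{An auxiliary polynomial}

\begin{lem}\label{lem m}
For $k\geq3$ there is a monic polynomial $m\in\Z[\lambda]$ of degree $k$ with $m(0)=1$, such that $m$ and $\widetilde m=\lambda^km(1/\lambda)$ generate the unit ideal of $\Z[\lambda]$.
\end{lem}

\begin{proof}
For $k=2j+1$ take $m=\lambda^k-\lambda^j+1$. Then $m-\widetilde m=\lambda^j(\lambda-1)$ and $m(0)=m(1)=1$. For $k=2j$ take
\[
m=\lambda^k-\big(1+(-1)^j\big)\lambda^j-\lambda^{j-1}+1.
\]
Then $m-\widetilde m=\lambda^{j-1}(\lambda^2-1)$, $m(0)=m(-1)=1$, and $m(1)=\pm1$. In both cases $m-\widetilde m$ is invertible modulo $m$.
\end{proof}

The polynomials $\theta_i=\lambda^{i-1}(\lambda+1)^{k-i}$, $i=1,\dots,k$, form a $\Z$-basis of the polynomials of degree less than $k$. Write $m=(\lambda+1)^k+\sum_{i\geq2}c_i\theta_i$ with $c_i\in\Z$. Using the $k\times k$ matrix units $E_{ij}$, put
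\[
P=\one-\sum_{i<k}E_{i,i+1},\qquad Q=\one+\sum_{i\geq2}c_iE_{1i},\qquad
N=\lambda P+Q^T,\qquad \widetilde N=\lambda Q+P^T.
\]
The cofactors of the first column of $N$ are $\theta_1,\dots,\theta_k$. Hence $\det N=m$. Since $\widetilde N(\lambda)=\lambda N(1/\lambda)^T$, we also have $\det\widetilde N=\widetilde m$.

\subsection{Proof of Theorem \ref{thm exotic}}

Let $w=(1,0,\dots,0)^T\in\Z^k$ and $\xi\in R^k$. Consider the sesquilinear form on $R^n$ whose matrix in a basis $a_1,\dots,a_k,b_1,\dots,b_k,e$ is
\[
F_\xi=\begin{pmatrix}\one&P&\xi\\-Q&0&w\\0&0&1\end{pmatrix}.
\]
The matrices $P$ and $Q$ are upper triangular with ones on the diagonal. Therefore the basis
\[
a_1,\ a_1+b_1,\ \dots,\ a_k,\ a_k+b_k,\ e
\]
is exceptional. Its Gram matrix $G$ has $G_{12}=2$. Put
\[
\Phi_\xi=\det(\lambda G-G^\dag)=\det(\lambda F_\xi-F_\xi^\dag).
\]

The upper left $2k\times2k$ block of $\lambda F_\xi-F_\xi^\dag$ has determinant $m\widetilde m$, and its inverse is
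\[
\begin{pmatrix}(\lambda-1)\one&N\\-\widetilde N&0\end{pmatrix}^{-1}
=\begin{pmatrix}0&-\widetilde N^{-1}\\N^{-1}&(\lambda-1)N^{-1}\widetilde N^{-1}\end{pmatrix}.
\]
The Schur complement formula gives
\begin{equation}\label{linear}
\Phi_\xi-\Phi_0=\lambda\big(\widetilde m\,w^T\adj(N)\,\xi-m\,\xi^\dag\adj(\widetilde N)\,w\big)
=\lambda\,(\widetilde m\varphi-m\widetilde\varphi),
\end{equation}
where
\[
\varphi=\sum_{i=1}^k\xi_i\theta_i,\qquad \widetilde\varphi=\lambda^{k-1}\varphi^*(1/\lambda),
\]
and $*$ acts on the coefficients. As $\xi$ varies, $\varphi$ runs through all polynomials over $R$ of degree less than $k$.

Let $\Phi$ be the right-hand side of \eqref{ME}. Both $\Phi$ and $\Phi_0$ are monic of degree $n$ and satisfy $\lambda^nf^*(1/\lambda)=-f$. Hence $\Phi-\Phi_0=\lambda g$, where $g$ has degree less than $2k$ and
\[
\lambda^{2k-1}g^*(1/\lambda)=-g.
\]
By Lemma \ref{lem m} there are unique $\varphi,\psi\in R[\lambda]$ of degree less than $k$ with $g=\widetilde m\varphi-m\psi$. The symmetry of $g$ gives $g=\widetilde m\widetilde\psi-m\widetilde\varphi$. So $\psi=\widetilde\varphi$ by uniqueness. For the corresponding $\xi$ we have $\Phi_\xi=\Phi$ by \eqref{linear}.\qed

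\end{document}
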